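\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\HH{\mathbb H}\def\LL{\mathcal L}
\def\SO{\operatorname{SO}}\def\SL{\operatorname{SL}}\def\PSL{\operatorname{PSL}}
\def\Isom{\operatorname{Isom}}\def\AdS{\operatorname{AdS}}
\def\Ad{\operatorname{Ad}}\def\ad{\operatorname{ad}}
\def\tSL{\widetilde{\operatorname{SL}}(2,\R)}
\def\fg{\mathfrak g}\def\fii{\mathfrak i}\def\fj{\mathfrak j}\def\fn{\mathfrak n}
\def\fs{\mathfrak s}\def\fc{\mathfrak c}\def\fp{\mathfrak p}\def\fq{\mathfrak q}
\def\ff{\mathfrak f}\def\fl{\mathfrak l}\def\fr{\mathfrak r}\def\fz{\mathfrak z}
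\def\fsl{\mathfrak{sl}(2,\R)}\def\fso{\mathfrak{so}}

\begin{document}
\title{Compact quotients of homogeneous spacetimes in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the compact quotients of maximal homogeneous Lorentz geometries, with no restriction on the dimension or on the isometry group. Up to a finite cover, either the quotient fibres over a closed anti de Sitter manifold, or its fundamental group maps onto a uniform lattice of a semisimple Lie group with virtually polycyclic kernel. This follows from a theorem of Bieberbach type which holds for all Lorentz geometries.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A closed locally homogeneous Riemannian manifold is the quotient of a homogeneous space by a uniform lattice of isometries, so the theory of lattices describes it. In Lorentz signature the isotropy may be non-compact. The fundamental group is then no longer a uniform lattice, and the geometries have been studied one at a time. The known results fall into two families.

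$\bullet$ In dimension three, Dumitrescu and Zeghib \cite{DZ} found the geometries which have compact forms and described these forms. Allout, Belkacem and Zeghib \cite{ABZ} completed the proof by treating all three-dimensional homogeneous plane waves.

$\bullet$ In higher dimension there are structure theorems for particular models, such as Minkowski space \cite{GK,GM}, Cahen--Wallach spaces \cite{KO} and homogeneous plane waves \cite{HKMZ}.

The question behind these works is whether Lorentz geometry has a general Bieberbach theorem. The simplest guess is that the fundamental group virtually lies in a connected group acting properly, but this fails for Cahen--Wallach spaces \cite{KO}. Our purpose is to prove a version which is valid for every geometry.

\subsection{Results on compact quotients}

\subsubsection{Some terminology}
A \emph{Lorentz geometry} is a simply connected homogeneous Lorentz manifold $X$ all of whose Killing fields are complete. The last condition is the usual maximality of the model. The non-flat plane waves of \cite{ABZ} satisfy it, although most of them are geodesically incomplete. We write $G=\Isom_0(X)$.

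A \emph{compact quotient} of $X$ is a closed manifold $M=\Gamma\backslash X$, where $\Gamma$ acts freely, properly discontinuously and isometrically. Every closed, geodesically complete, locally homogeneous Lorentz manifold is of this form. So is every closed Lorentz manifold which is locally homogeneous of dimension three \cite{DZ}, or locally symmetric \cite{AH}.

\subsubsection{Fundamental groups}

\begin{theorem}\label{pi1}
Let $M$ be a compact quotient of a Lorentz geometry of any dimension. After passing to a finite cover, one of the following holds.
\begin{itemize}
\item[(a)] There is an exact sequence
$$1\to\Theta\to\pi_1(M)\to\Delta\to1,$$
where $\Theta$ is virtually polycyclic and $\Delta$ is a uniform lattice in a connected semisimple Lie group $Q$, possibly trivial, with no centre and no compact factor.
\item[(b)] $M$ is a fibre bundle over a closed anti de Sitter manifold of odd dimension at least $5$, with locally homogeneous Riemannian fibres.
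\end{itemize}
\end{theorem}

Alternative (a) is what holds in Riemannian signature (Corollary \ref{riem}). Thus closed anti de Sitter manifolds are the only possible source of fundamental groups of another kind.

\subsubsection{Bieberbach rigidity}
Theorem \ref{pi1} comes from the following description of the action of $\Gamma$.

\begin{theorem}\label{main}
Let $M=\Gamma\backslash X$ be a compact quotient of a Lorentz geometry. After replacing $\Gamma$ by a subgroup of finite index, one of the following holds.
\begin{enumerate}
\item There are a closed transitive subgroup $G'\subset G$ containing $\Gamma$, a $G'$-equivariant fibration $X\to Y$ over a Riemannian homogeneous space, and a closed connected nilpotent subgroup $R\subset G'$, possibly trivial, with the following properties. The group $R$ acts simply transitively on each fibre, $\Gamma$ normalizes $R$, and the closure of $\Gamma R$ acts properly on $X$.
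\item There is a $G$-equivariant fibration $X\to Y$ over a Riemannian homogeneous space, and a normal subgroup $\tSL$ of $G$ acts simply transitively on each fibre. The induced isometric action of $\Gamma$ on $\HH^2\times Y$ is cocompact and has virtually cyclic kernel. The closure of its image has central identity component.
\item $X=\widetilde{\AdS}_{2m+1}\times Y$ with $m\ge2$ and $Y$ Riemannian. The projection of $\Gamma$ to $\Isom(\widetilde{\AdS}_{2m+1})$ acts freely, properly discontinuously and cocompactly on $\widetilde{\AdS}_{2m+1}$.
\end{enumerate}
Cases (1) and (2) give alternative (a) of Theorem \ref{pi1}, and case (3) gives (b). In case (1), the exact sequence comes from a fibration of $M$ over the locally symmetric space of $\Delta$.
\end{theorem}

In (2), $G$ acts on $\HH^2$ through its adjoint action on $\fsl$, and finite groups count as virtually cyclic.

\begin{remark}
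The three-dimensional non-flat plane wave with a compact model \cite{ABZ} is in case (1), with $R=\R^2$ and $Y=\R$. For an example with $\Theta$ and $\Delta$ both infinite, let a surface group $\Delta$ act on $\Z^2$ through the powers of a hyperbolic matrix. Then $\Z^2\rtimes\Delta$ gives a compact quotient of $\R^{1,1}\times\HH^2$. Closed anti de Sitter $3$-manifolds are in case (2).
\end{remark}

\subsubsection{Geometries without compact quotients}
One family of geometries has a special role, because the non-compact part of its isotropy involves both a simple factor and the nilradical. We call it the \emph{Schr\"odinger type}; it is type (S) of Proposition \ref{types}. Its basic local models are
$$\frac{2\,du\,dv+dx_1^2+\dots+dx_m^2+dr^2}{r^2}\pm\frac{du^2}{r^4},\qquad m\ge1.$$

\begin{theorem}\label{schr}
A Lorentz geometry of Schr\"odinger type has no compact quotient.
\end{theorem}

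\begin{remark}
We do not classify closed anti de Sitter manifolds. Nor do we list the geometries for which case (1) occurs. Already for Cahen--Wallach spaces this is an arithmetic question \cite{KO}.
\end{remark}

\subsubsection{Literature}
For Minkowski space the group $Q$ is trivial, and Theorem \ref{pi1} becomes the theorem of Goldman and Kamishima \cite{GK}. The use of syndetic hulls goes back to Fried and Goldman \cite{FG}. The closest predecessor of case (1) is the theorem of Hanounah, Kath, Mehidi and Zeghib \cite{HKMZ} that compact quotients of homogeneous plane waves are standard or semi-standard. Case (2) extends the work of Kulkarni and Raymond \cite{KR}. Closed anti de Sitter manifolds of higher dimension were studied by Zeghib \cite{Zeg}. Closed locally symmetric spacetimes are the subject of a recent preprint of Allout \cite{All}, and for symmetric $X$ we claim no priority over it. The main point here is that $X$ is arbitrary.

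In the anti de Sitter case we adapt the proof of the sharpness theorem of Kassel and Tholozan \cite{KT}. We apply it to subsets which are not groups, since the projection of $\Gamma$ to a factor need not be discrete. The splitting caused by semisimple isotropy is known \cite{ADZ,Fra}.

\subsection{Organization of the article}
Sect.~\ref{s2} recalls the Riemannian case. Sect.~\ref{s3} is preparatory and sorts Lorentz geometries into six types. Sect.~\ref{s4} constructs syndetic hulls. The trichotomy of Theorem \ref{main} is proved in Sect.~\ref{s5} for the types governed by a nilpotent ideal, and in Sect.~\ref{s7} for those governed by a semisimple ideal. The remaining type is excluded in Sect.~\ref{s6}. Sect.~\ref{s8} deduces Theorem \ref{pi1} and the last assertions of Theorem \ref{main}.

\section{The Riemannian case.}\label{s2}

For a connected Lie group $G$, let $Q(G)$ be the adjoint group of $G/\operatorname{Rad}(G)$ divided by its compact factors. The kernel of $G\to Q(G)$ is amenable. We use the following classical facts (see \cite{Rag}).

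\begin{itemize}
\item[(F1)] (Auslander; \cite[Theorem 8.24]{Rag}.) Let $S\subset G$ be closed, connected, solvable and normal, and let $E\subset G$ be closed with $E^0$ solvable. Then $(\overline{ES})^0$ is solvable.
\item[(F2)] (Borel.) A closed subgroup of finite covolume in $Q(G)$ is Zariski dense.
\item[(F3)] (Tits, Mostow.) An amenable discrete subgroup of $G$ is virtually polycyclic.
\item[(F4)] If $L\subset G$ is closed and unimodular, then $L\backslash G$ carries a measure which $G$ multiplies by a character. If $L\backslash G$ is compact, this measure is invariant.
\end{itemize}
Recall also that, for closed subgroups $L$ and $J$, the action of $L$ on $G/J$ is proper (resp.\ cocompact) if and only if the action of $J$ on $L\backslash G$ is.

\begin{lemma}\label{lattice}
Let $E\subset G$ be a closed cocompact subgroup with $E^0$ solvable. If the closure of its image in $Q(G)$ has finite covolume, then this image is a uniform lattice.
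\end{lemma}

\begin{proof}
By (F1), the closure $E_1$ of the image of $E$ in $G/\operatorname{Rad}(G)$ has solvable identity component. Let $E_2$ be the closure of the product of $E_1$ with the centre. Then $[E_2,E_2]\subset E_1$, so $E_2^0$ is solvable. Dividing by the centre and the compact factors, we see that the closure of the image of $E$ in $Q(G)$ has solvable identity component. By (F2) this component is normal in $Q(G)$, hence trivial.
\end{proof}

Together with (F3), this gives:

\begin{corollary}\label{riem}
A uniform lattice of $G$ projects onto a uniform lattice of $Q(G)$ with virtually polycyclic kernel.
\end{corollary}

\section{The types of Lorentz geometries.}\label{s3}

Let $X=G/I$ be a Lorentz geometry, $x_0$ its base point and $V=T_{x_0}X$. Gothic letters denote Lie algebras. Let $e,h,f$ be the standard basis of $\fsl$, and $e_1,e_2$ the standard basis of $\R^2$, with $e\cdot e_2=e_1$.

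\begin{proposition}\label{types}
The group $\Isom(X)$ has finitely many components. Moreover $I=K\ltimes J$ with $K$ compact, and one of the following holds.
\begin{itemize}
\item[(U)] $J$ is unipotent, possibly trivial, and $\fj$ lies in a nilpotent ideal $\fn$ of $\fg$.
\item[(B)] $J=\exp\R b$ is a group of boosts. The map $\ad b$ is diagonalizable, and its non-zero eigenvalues $\pm1$ are simple. The two eigenlines generate a nilpotent ideal $\fn$.
\item[(M)] $J=\SO_0(1,k)$ with $k\ge2$, and $\fg=(\fj\oplus\fc)\ltimes\fn$. Here $\fn=\R^{1,k}$ is abelian and $\fc$ acts on it by scalars.
\item[(C)] $J=\SO_0(1,k)$ with $k\ge2$, $X=X_0\times Y$ and $G=\Isom_0(X_0)\times C$. Here $X_0$ is the simply connected de Sitter or anti de Sitter space of dimension $k+1$, and $Y=C/K$ is Riemannian.
\item[(T)] $G=\tSL\times C$, $K\subset C$ and $J=\exp\R(a+z)$. Here $a\in\fsl$ is non-zero and hyperbolic or nilpotent, and $\R z$ is an ideal of $\fc$, possibly zero.
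\item[(S)] $\fg=(\fsl\oplus\fc)\oplus(\R^2\otimes W)$, where $W$ is Euclidean of dimension $m\ge1$ and $\fc\oplus(\R^2\otimes W)$ is an ideal. For some $z\in\fc$, the space $\fn=\R z\oplus(\R^2\otimes W)$ is a Heisenberg ideal, with
$$[v\otimes w,v'\otimes w']=\det(v,v')\langle w,w'\rangle z .$$
On $\fn/\R z$, the algebra $\fsl$ acts through $\R^2$, and $\fc$ acts through infinitesimal similarities of $W$. Finally $J$ is unipotent and $\fj\oplus\R z=\R e\oplus(e_1\otimes W)\oplus\R z$.
\end{itemize}
\end{proposition}

\subsection{The isotropy}
The metric is analytic, so germs of Killing fields extend to $X$ \cite{Nom}. A linear isometry of $V$ preserving the curvature and all its covariant derivatives is the differential of a local isometry. This local isometry induces an automorphism of $(\fg,\fii)$, and therefore extends to $X$. So the full isotropy group is real algebraic, $I$ is its identity component, and $\Isom(X)$ has finitely many components. We shall also use that taking $1$-jets at $x_0$ embeds $\fg$ in $V\oplus\fso(V)$, equivariantly under $I$.

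If $I$ is compact, we are in type (U). If $I$ is non-compact and preserves no null line, then $I=\SO_0(1,k)\times K$ with $k\ge2$ \cite{DO}.

If $I$ preserves a null line, algebraicity gives $I=(A\times K)\ltimes U$, where $A$ is trivial or a group of boosts and $U$ is unipotent. One of $A$ and $U$ is trivial, by the argument of \cite[Sect.~2.2]{ABZ}. Indeed, otherwise $AU$ is cocompact in a subgroup $\SO_0(1,k)$ with $k\geq2$. The orbits of the curvature tensors under this subgroup are compact, hence are points. So it lies in $I$, and $I$ preserves no null line.

\subsection{Reductive isotropy}
Let $J=\SO_0(1,k)$ with $k\ge2$. As a $J$-module, $\fg=\fj\oplus\R^{1,k}\oplus\fc$, where $\fc$ is the centralizer of $\fj$. Put $\fs=\fj\oplus\R^{1,k}=[\fj,\fg]$. It is a subalgebra because $\Lambda^2\R^{1,k}$ has no trivial component. It is normalized by $\fc$, so it is an ideal.

The $\fs$-orbit of $x_0$ is Lorentz of dimension $k+1$, with isotropy $\fso(1,k)$. It therefore has constant curvature, and $\fs$ is its Killing algebra. If the curvature is zero, we take for $\fn$ the radical of $\fs$ and get type (M) by Schur's lemma. Otherwise $\fs$ is semisimple, so $\fg=\fs\oplus\fc$ is a direct sum, with $\mathfrak k\subset\fc$. The two factors of $X$ are orthogonal by $J$-invariance. This is type (C).

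Now let $I=\exp\R b\times K$, with $b$ a boost. By the jet embedding $\ad b$ is diagonalizable. It vanishes on $\fii$, so $\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1$ with $\dim\fg_{\pm1}=1$. The ideal $\fg_{-1}+[\fg_{-1},\fg_1]+\fg_1$ is abelian, Heisenberg or $\fsl$. The first two cases give type (B). In the third, $\fg=\fsl\oplus\fc$ with $\fc\subset\fg_0$. Hence $b=a+z$, with $a$ hyperbolic and $z$ central in $\fc$.

In this last case $\mathfrak k\subset\fc$, since no non-zero elliptic element of $\fsl$ commutes with $a$. The kernel of the action of $\widetilde G$ on $X$ lies in the subgroup generated by $\mathfrak k$. So $G=\tSL\times C$, and this is type (T).

\subsection{Unipotent isotropy}
Let $I=K\ltimes J$ with $J\ne1$ unipotent. Then $I$ fixes a null vector, which extends to a $G$-invariant vector field $\xi$. We have $\fj=\fii\cap(\xi\wedge\xi^\perp)$. For $0\ne u\in\fj$, the endomorphism $u^2$ of $V$ has kernel $\xi^\perp$ and image $\R\xi$.

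\begin{lemma}
For every $y\perp\xi$ we have $\nabla_y\xi\in\R\xi$.
\end{lemma}

\begin{proof}
The endomorphism $D=\nabla\xi$ of $V$ commutes with $\fj$ and takes values in $\xi^\perp$. Put $E=\fj V$. Then $E^\perp$ is the common kernel of $\fj$, and we have $E+E^\perp=\xi^\perp$ and $E\cap E^\perp=\R\xi$. Commutation gives $DE=\fj DV\subset\R\xi$ and $DE^\perp\subset E^\perp$. It remains to show that $DE^\perp\subset E$.

Let $y\in E^\perp$, and let $(y,\Phi)$ be the jet of a Killing field. This field commutes with $\xi$, so $\Phi\xi=Dy$. Applying $u\in\fj$ twice gives the jet $(0,[u,[u,\Phi]])$. The double bracket lies in $\xi\wedge\xi^\perp$ and in $\fii$, hence in $\fj$. So its image is contained in $E$. Since
$$[u,[u,\Phi]]=\Phi u^2+u(u\Phi-2\Phi u),$$
we get $\Phi\xi\in E$.
\end{proof}

Hence $\xi^\perp$ is tangent to a foliation, and the flow of $\xi$ preserves the degenerate metric of each leaf. Let $F$ be the leaf of $x_0$. The Killing fields tangent to $F$ form a subalgebra $\fp$ of codimension one. Those which are proportional to $\xi$ along $F$ form an ideal $\fq$ of $\fp$.

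\begin{lemma}
The algebra $\fq$ is abelian, $\fq\cap\fii=\fj$, and $\dim\fq/\fj\le1$.
\end{lemma}

\begin{proof}
An element of $\fq\cap\fii$ acts trivially on $\xi^\perp/\R\xi$, so it lies in $\fj$. Conversely, $u\in\fj$ induces a Killing field with zero $1$-jet on the local Riemannian quotient $F/\xi$. So $u\in\fq$ by analyticity. Evaluation at $x_0$ embeds $\fq/\fj$ in $\R\xi$.

Since $\fj\xi=0$, we have $[\fj,\fq]\subset\fj$, and therefore $[\fq,\fq]\subset\fj$. The same holds at every point of $F$. So the fields in $[\fq,\fq]$ vanish on a hypersurface, and they are zero.
\end{proof}

Let $\ff$ be the largest ideal of $\fg$ contained in $\fp$. Put
$$\fn=\sum_{g\in G}\Ad(g)(\fq\cap\ff).$$
This ideal of $\fg$ is a sum of abelian ideals of $\ff$, so it is nilpotent. If $\fj\subset\ff$, we are in type (U).

Suppose that some $u\in\fj$ is not in $\ff$. By Lie's classification of transitive algebras on the line, $\fg/\ff$ is $\R$, $\mathfrak{aff}(\R)$ or $\fsl$. The isotropy $\fp/\ff$ contains the non-zero $\ad$-nilpotent class of $u$. So $\fg/\ff=\fsl$, and $\fp/\ff$ is a Borel subalgebra. The image of the abelian ideal $\fq$ is its nilradical.

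The ideal $\{y:[y,\ff]\subset\fn\}$ contains $u$, so it maps onto $\fg/\ff$. By Levi's theorem it contains a copy $\langle e,h,f\rangle$ of $\fsl$ complementary to $\ff$, which we choose with $\fp=\R e+\R h+\ff$.

Since $\fq$ is $\ad h$-invariant, it contains an element $e+y$ with $y\in\ff$ of weight $2$. Then $y\in\fn$. Moreover $(\ad(e+y))^2\ff\subset[\fq,\fq]=0$. So $e$ acts with square zero on the quotients of the lower central series of $\fn$. It acts trivially on $\ff/\fn$. Therefore, as an $\fsl$-module,
$$\ff=\fc\oplus(\R^2\otimes W)$$
with $\fc$ and $W$ trivial. In particular $y=0$ and $e\in\fq$.

Now $\fq$ contains $[e,\ff]=e_1\otimes W$ and commutes with $e$. Thus
$$\fq=\R e\oplus(e_1\otimes W)\oplus\fz,\qquad\text{where }\fz=\fq\cap\fc.$$
The space $\fz$ commutes with $\fsl$ and with $e_1\otimes W$, hence with $\R^2\otimes W$. It is normalized by $\fc$, so it is an ideal of $\fg$. By equivariance, $[v\otimes w,v'\otimes w']=\det(v,v')\beta(w,w')$, where $\beta$ is symmetric with values in $\fz$.

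Being an ideal contained in $\fq$, the space $\fz$ consists of fields everywhere proportional to $\xi$. If such a field vanishes at a point, its derivative there is skew of rank at most one, so the field is zero. Hence $\dim\fz\le1$ and $\fz\cap\fii=0$.

No non-zero element of $\fj$ is conjugate to a multiple of $e$. Indeed $(\ad e)^2\fg=\R e$, so such an element would have square zero on $V$. If $\fz$ were zero, $u$ would be a multiple of some $e+e_1\otimes w$, which is conjugate to $e$ under $\exp(e_2\otimes W)$. Hence $\fz=\R z\neq0$ and $\fq=\fj\oplus\R z$.

If $W=0$, then $\fg=\fsl\oplus\fc$, and $\fj=\R(e+z)$ after scaling $z$. As in the hyperbolic case, we get type (T).

If $W\ne0$, each $w\neq0$ gives an element $u_w=e_1\otimes w+cz$ of $\fj$. Since $f\notin\fp$, the bracket $[u_w,[u_w,f]]=-\beta(w,w)$ is non-zero. So $\beta$ is definite, and $\fc$ preserves it up to scale. This is type (S), and Proposition \ref{types} is proved. \qed

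\medskip
From now on $M=\Gamma\backslash X$ is a compact quotient with $\Gamma\subset G$. Since $I/J$ is compact, $\Gamma$ also acts freely, properly and cocompactly on $G/J$.

\section{Syndetic hulls.}\label{s4}

In this section $G$ may be any closed connected transitive group of isometries containing $\Gamma$, and $I$ is its isotropy. We call a subgroup $S\subset G$ \emph{split} if it is closed, connected, solvable and normal, and all eigenvalues of $\Ad(S)$ are real.

\begin{fact}[{\cite[Theorem 5.4]{Wit}}]\label{witte}
Let $\Gamma_1$ be a closed subgroup of a simply connected solvable Lie group $H_1$. Suppose that the Zariski closure of $\Ad\Gamma_1$ contains a maximal compact torus of the Zariski closure of $\Ad H_1$. Then $\Gamma_1$ is cocompact in a unique closed connected subgroup of $H_1$.
\end{fact}

\begin{proposition}\label{hull}
Let $S$ be split and put $H=\overline{\Gamma S}$. Then $\Gamma$ is a uniform lattice in a closed subgroup $L\subset H$ such that $L^0$ is solvable, $L^0S=H^0$, and $R=L\cap S$ is connected. In particular $L$ acts properly on $X$. Moreover:
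\begin{itemize}
\item[(i)] If $I\cap S$ is contractible and cocompact in $I$, then $R$ acts simply transitively on every $S$-orbit.
\item[(ii)] If $\dim S>\dim I/K_I$, where $K_I$ is a maximal compact subgroup of $I$, then $R\ne1$.
\end{itemize}
\end{proposition}

\begin{proof}
By (F1), $H^0$ is solvable. Put $\Gamma_0=\Gamma\cap H^0$, so that $\Gamma_0S$ is dense in $H^0$. The identity component of the Zariski closure of $\Ad H^0$ is the semidirect product of a compact torus with the normal subgroup of elements having positive eigenvalues. This normal subgroup contains $\Ad S$, so $\Gamma_0$ has dense image in the torus. Hence the Zariski closure of $\Ad\Gamma_0$ contains a maximal compact torus.

Apply Fact \ref{witte} to the preimage of $\Gamma_0$ in the universal cover of $H^0$, and let $L_0\subset H^0$ be the image of the resulting group. It is closed and connected, and $\Gamma_0$ is a uniform lattice in it. By uniqueness, $\Gamma$ normalizes $L_0$.

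A connected Lie subgroup of a simply connected solvable group is closed, and the quotient is contractible. It follows that $L_0\backslash H^0$ is contractible. It also follows that the dense subgroup $L_0S$, whose preimage is connected, equals $H^0$.

Put $L=\Gamma L_0$. Then $L\cap H^0=L_0$, so $L$ is closed and $L^0=L_0$. We have $H=LS$ and
$$L\backslash H=L_0\backslash H^0=R\backslash S.$$
This space is contractible, so $R$ is connected.

(i) Let $x\in X$ have stabilizer $I_x$. The group $G/S$ acts properly on $S\backslash X$, so the orbit $Hx$ is closed and $\Gamma\backslash Hx$ is compact. Hence $H\cap I_x$ acts cocompactly on $L\backslash H$, and so does its cocompact subgroup $S\cap I_x$. This action is proper. It is free, because the contractible group $S\cap I_x$ has no non-trivial compact subgroup. The quotient is a closed contractible manifold, that is, a point. So $S\cap I_x$ is simply transitive on $R\backslash S$, and $R$ is simply transitive on $Sx$.

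(ii) Suppose that $R=1$. Then $S$ is contractible and $L\to H/S$ is an isomorphism. So $\Gamma$ embeds discretely in $G/S$ and acts properly on $G/K_IS$. This action is free, since a finite subgroup of $K_IS$ is conjugate into $K_I$ and then fixes a point of $X$. Both fibrations
$$M\longleftarrow\Gamma\backslash G/K_I\longrightarrow\Gamma\backslash G/K_IS$$
have contractible fibres. So the closed manifold $M$ is homotopy equivalent to a manifold of dimension $\dim M+\dim I/K_I-\dim S<\dim M$. This contradicts the existence of a fundamental class modulo $2$.
\end{proof}

\section{Proof of Theorem \ref{main} in the nilpotent case.}\label{s5}

We treat the types (U), (B) and (M). After passing to a subgroup of finite index in $\Gamma$, we construct:
\begin{itemize}
\item a closed connected transitive group $G'\supset\Gamma$, with isotropy $I'$;
\item a closed normal subgroup $S'\subset G'$ such that $I'/(I'\cap S')$ is compact;
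\item a closed subgroup $L\subset G'$, with $L^0$ solvable, in which $\Gamma$ is a uniform lattice;
\item a closed connected nilpotent subgroup $R\subset L\cap S'$, normal in $L$, which is simply transitive on each $S'$-orbit.
\end{itemize}
Then $G'/S'$ acts on $Y=S'\backslash X$ with compact isotropy, and case (1) holds.

\subsection{Type (U)}
Take $G'=G$, and let $S'=N$ be the closure of $\exp\fn$. It is nilpotent and $\Ad N$ is unipotent, so $I\cap N=J$. Proposition \ref{hull}(i) applies.

\subsection{Type (B)}\label{boost}
Let $N$ be as above. Take $G'=G$ and $S'=JN$. This subgroup is normal because $[b,\fg]\subset\fn$. It is closed because the eigenvalues of $\Ad(\exp(tb)n)$ include $e^{\pm t}$. It is split and $I\cap S'=J$. So Proposition \ref{hull}(i) gives $L$ and $R$, with $\fs'=\fr\oplus\R b$.

We claim that $R=N$. If not, $\fr$ contains an element $b+y$ with $y\in\operatorname{Lie}(N)$. After conjugating by $N$ we may assume that $[b,y]=0$. Then $\ad b$ is the semisimple part of $\ad(b+y)$, so it preserves $\fr$. Hence $\fr$ contains $[b,\fs']$, which generates $\fn$. Since $R$ is closed, it contains $N$, and the dimensions force $R=N$.

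\subsection{Type (M)}
The group $S=JN$, with $N=\exp\fn$, is a closed normal copy of the connected Poincar\'e group, since $\Ad$ embeds that group as a closed subgroup. Dividing the action on $\fn$ by scalars gives a retraction $\lambda:G\to J$. Its kernel is connected and transitive, with isotropy $K$. There are two cases.

\subsubsection{No subgroup of finite index in $\Gamma$ preserves a null line of $\fn$}
Consider the subspaces of $\fn$ which contain a timelike vector and are invariant under a subgroup of finite index. Choose one, $\fn'=\R^{1,m}$, of least dimension. We may assume that $\Gamma$ lies in
$$G'=\lambda^{-1}\big(\SO_0(1,m)\times\SO(k-m)\big).$$
If $m=0$, then $I'$ is compact, and we take $S'=R=1$ and $L=\Gamma$.

Let $m\ge1$. Then $\Gamma$ is irreducible on $\fn'$. Indeed, a proper non-zero invariant subspace cannot be degenerate, so either it or its orthogonal would contradict minimality. Apply Proposition \ref{hull} to the split subgroup $N'=\exp\fn'$ of $G'$. We have $\dim N'=m+1$ and $\dim I'/K_{I'}=m$, so $R\ne1$ by (ii). By irreducibility $R=N'$. We take $S'=\SO_0(1,m)N'$, which has the same orbits as $N'$.

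\subsubsection{$\Gamma$ preserves a null line $\R v$ of $\fn$}
Let $P=(\SO(k-1)\times A)\ltimes U$ be the stabilizer of this line in $J$, with $A=\exp\R b$. Take $G'=\lambda^{-1}(P)$ and the split subgroup $S'=AUN$. Proposition \ref{hull}(i) gives $L$ and $R$. If $R\subset UN$, then $R$ is nilpotent and we are done.

Otherwise, as in \ref{boost}, we conjugate so that $\fr$ contains an element $b+y$ with $[b,y]=0$. Then $\fr$ is graded by $\ad b$. Write $\fn=\R v'\oplus\fn_0\oplus\R v$, with weights $-1,0,1$. The projection $\fr\to\fs'/(\R b+\mathfrak u)=\fn$ is a graded isomorphism. So $\fr_{-1}=\R v'$ and $\fr_1=\R(v+u)$ for some $u\in\mathfrak u$.

The element $[v+u,[v+u,v']]=u^2v'$ lies in $\fr_1\cap\R v$, and it is non-zero if $u\ne0$. Hence $u=0$. Since $\fr_0\subset\R b\oplus\fn_0$, we get $[\fr,\fr]=\R v\oplus\R v'$.

The group $\Gamma$ normalizes $R$, so it preserves this plane. Thus $\Gamma\subset\lambda^{-1}(\SO(k-1)\times A)$. We take this smaller group as $G'$, and apply \ref{boost} with the ideal $\R v\oplus\R v'$. \qed

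\section{The Schr\"odinger type, proof of Theorem \ref{schr}.}\label{s6}

Suppose that $X$ is of type (S) and has a compact quotient. Put $Z=\exp\R z$.

\begin{lemma}
The group $\Gamma$ is a uniform lattice in a closed subgroup $L$ containing $Z$.
\end{lemma}

\begin{proof}
If $\overline Z$ is compact, take $L=\Gamma\overline Z$. Otherwise $Z$ is closed. So is $N=\exp\fn$, because $N/Z$ acts faithfully and unipotently on $\fg/\R z$. Apply Proposition \ref{hull} to $N$. Since $\dim N=2m+1>m+1=\dim J$, we have $R\ne1$. It remains to prove that the image $\bar\fr$ of $\fr$ in $\R^2\otimes W$ is zero.

Every element $v\otimes w+cz$ with $v,w\ne0$ is conjugate to an element of $\fj$. Indeed, $\fsl$ moves $v$ to $e_1$, and then $\exp(\R\, e_2\otimes w)$ adjusts $c$. Such an element generates a non-compact group with a fixed point. As $R$ acts properly, $\bar\fr$ contains no non-zero decomposable tensor.

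The group $G$ maps onto $\PSL(2,\R)$, and $J$ maps onto $\exp\R e$. So $\Gamma$ acts cocompactly on $(\R^2\setminus0)/{\pm1}$. A subgroup of $\PSL(2,\R)$ without hyperbolic elements preserves either a norm or the absolute value of a linear form, so it is not cocompact there. Hence some $\gamma\in\Gamma$ acts on $\R^2\otimes W$ as $g\otimes c$, with $g$ hyperbolic and $c$ a similarity.

Let $v_\pm$ be the eigenvectors of $g$. The eigenvalues of $\gamma$ have one modulus on $v_+\otimes W$ and a different one on $v_-\otimes W$. So $\bar\fr$ is the sum of its intersections with these two spaces. Both consist of decomposable tensors, and therefore $\bar\fr=0$.
\end{proof}

The group $J$ acts properly and cocompactly on $L\backslash G$, and $Z$ acts trivially. So the abelian algebra $\fj_1=\R e\oplus(e_1\otimes W)$ generates a free, proper and cocompact action of $\R^{m+1}$ on $L\backslash G$.

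Since $L$ has a lattice, it is unimodular. The measure given by (F4) is invariant under $\fj_1$ and under $h$, because they lie in $[\fg,\fg]$. Dividing it by the Haar measure of $\R^{m+1}$ gives a finite non-zero measure on the compact orbit space. But $\exp(th)$ normalizes $\fj_1$ with Jacobian $e^{(m+2)t}$, so it multiplies this finite measure by a constant different from $1$. This is impossible. \qed

\section{Proof of Theorem \ref{main} in the semisimple case.}\label{s7}

We treat the types (C) and (T).

\subsection{Proper cocompact subsets}
Define a closed normal subgroup $S\supset J$ as follows. In type (C), let $S=\Isom_0(X_0)$. In type (T), put $Z=\exp\R z$. If $Z$ is closed and non-compact, let $S=\tSL\times Z$. If $\overline Z$ is compact, let $S=\tSL$ and replace $J$ by $\exp\R a$. The two choices of $J$ agree modulo $\overline Z$, so $\Gamma$ is still proper and cocompact on $G/J$.

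To deal with the infinite centre, we use a central element $\delta\in S$ and a continuous function $\ell:G\to\R$. It is bounded on $J$, and it is a quasimorphism: $\ell(gg')-\ell(g)-\ell(g')$ is bounded.
\begin{itemize}
\item If $X_0$ is de Sitter, let $\delta=1$ and $\ell=0$.
\item If $X_0=\widetilde{\AdS}_{k+1}$, view it conformally as the product of a time axis with a hemisphere. Let $\delta$ be the time translation by $2\pi$, and let $\ell(g)$ be the time coordinate of $gx_0$. This is a quasimorphism because $S$ commutes with $\delta$ and preserves the causal order.
\item In type (T), let $\delta$ generate the kernel of $\tSL\to\SL(2,\R)$. Let $\ell(g)=g\cdot0$, for the action on $\widetilde{\R P^1}=\R$.
\end{itemize}
In the last two cases $\ell(\delta^i)$ grows linearly in $i$. Put $\bar S=S/\langle\delta\rangle$ and $F=\bar S/J$.

We call a subset $\Lambda\subset\bar S$ \emph{cocompact} if $\Lambda\Omega=F$ for some compact $\Omega\subset F$. We call it \emph{proper} if, for every compact $\Omega$, the set
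$$\{\lambda^{-1}\lambda':\lambda,\lambda'\in\Lambda,\ \lambda\Omega\cap\lambda'\Omega\ne\emptyset\}$$
is relatively compact. For $B\subset G$ compact and $r>0$, let $\Lambda(B,r)$ be the image in $\bar S$ of
$$\{s\in S\cap\Gamma B:\ |\ell(s)|\le r\}.$$

\begin{lemma}\label{subset}
For $B$ and $r$ large enough, $\Lambda(B,r)$ is proper and cocompact.
\end{lemma}

\begin{proof}
Take $B$ with $G=\Gamma BJ$. Each point of $F$ is represented by some $s\in S$ with $\ell(s)$ uniformly bounded. Write $s=\gamma bj$. Then $\gamma b$ lies in $S$, represents the same point, and has bounded $\ell$. This proves cocompactness.

Suppose that $\lambda\Omega$ meets $\lambda'\Omega$, and let $s,s'$ be lifts as in the definition. Then $s^{-1}s'\in\delta^iB'JB'$ for a compact set $B'$ depending only on $\Omega$. The bound on $\ell$ leaves finitely many possibilities for $\delta^i$. Also $s^{-1}s'\in B^{-1}\Gamma B$. Since $\Gamma$ is proper on $G/J$, the element $s^{-1}s'$ is bounded.
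\end{proof}

Suppose that $X_0$ is de Sitter, or that $\overline Z$ is compact. Then $\bar S=K_1JK_1$ with $K_1$ a compact subgroup, so a compact subset of $F$ meets all its translates, as in \cite{CM}. Every proper subset is then bounded. Since $F$ is not compact, there is no compact quotient.

In the remaining cases $F=\AdS_{k+1}$ with $k\ge2$, and $\bar S$ is a closed subgroup of $\SO_0(2,k)$. In type (T) we have $k=2$ and $F=\SL(2,\R)$, on which $\exp(tz)$ acts as right multiplication by $\exp(-ta)$.

\subsection{Limit sets}
Let $q$ be the quadratic form of $\R^{2,k}$, so that $\AdS_{k+1}=\{q=-1\}$. Fix an orthogonal basis with $q(\epsilon_1)=q(\epsilon_2)=-1$ and $q(\phi_1)=\dots=q(\phi_k)=1$. Let $\|\cdot\|$ be the Euclidean norm for which it is orthonormal.

Let $a(t_1,t_2)$ multiply $\epsilon_i\pm\phi_i$ by $e^{\pm t_i}$ for $i=1,2$, and fix the other $\phi_j$. Every $g\in\SO_0(2,k)$ can be written as
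$$g=\kappa\,a(\mu_1,\mu_2)\,\kappa',\qquad \mu_1\ge\mu_2\ge0,\quad\kappa,\kappa'\in\operatorname O(2)\times\operatorname O(k).$$
We use the pseudo-distance $d(g,g')=\mu_1(g^{-1}g')$. The following is the sharpness argument of \cite{KT}, adapted to subsets.

\begin{lemma}\label{sharp}
Let $\Lambda$ be proper and cocompact. There is a constant $c$ such that any $\lambda,\lambda'\in\Lambda$ are joined in $\Lambda$ by a chain of at most $c\,\mu_2(\lambda^{-1}\lambda')+c$ steps, each of length at most $c$.
\end{lemma}

\begin{proof}
Choose $r\ge1$ such that every $x\in\AdS_{k+1}$ satisfies $\|\nu^{-1}x\|\le r$ for some $\nu\in\Lambda$. We then say that $\nu$ is near $x$. Write $\lambda'^{-1}\lambda=\kappa a(\mu_1,\mu_2)\kappa'$, and start from $x=\lambda\kappa'^{-1}\epsilon_2$. Then $\lambda$ is near $x$, and $\|\lambda'^{-1}x\|\le e^{\mu_2}$.

Suppose that $\nu$ is near a point $x$ with $\|\lambda'^{-1}x\|\ge16r$. Decompose $\lambda'^{-1}\nu=\kappa_1a_1\kappa_1'$ as above, and put
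$$x'=\nu\,\kappa_1'^{-1}a(-\log4,-\log4)\,\kappa_1'\,\nu^{-1}x .$$
This divides by $4$ the two components of $\kappa_1'\nu^{-1}x$ which $a_1$ can expand, and multiplies the others by at most $4$. Hence
$$\|\nu^{-1}x'\|\le4r,\qquad\|\lambda'^{-1}x'\|\le\tfrac14\|\lambda'^{-1}x\|+4r\le\tfrac12\|\lambda'^{-1}x\|.$$
Choose $\nu'$ near $x'$. By properness, $d(\nu,\nu')$ is uniformly bounded.

After at most $1+\mu_2/\log2$ such steps, we reach a point with $\|\lambda'^{-1}x\|\le16r$. By properness again, the last element of the chain is at bounded distance from $\lambda'$.
\end{proof}

When $\mu_2(g)>0$, let $\Pi(g)=\kappa\langle\epsilon_1+\phi_1,\epsilon_2+\phi_2\rangle$. This plane is totally isotropic. The \emph{limit set} $\LL(\Lambda)$ consists of the limits of $\Pi(\lambda_n)$, for sequences $\lambda_n\to\infty$ in $\Lambda$.

Take a net in $\Lambda$ and join nearby points, to get a locally finite graph. By Lemma \ref{sharp}, the graph distance, $d(\lambda,\lambda')$ and $\mu_2(\lambda^{-1}\lambda')$ are comparable up to additive and multiplicative constants. We can therefore use the following theorem of Kapovich, Leeb and Porti, applied in $\SL(k+2,\R)$.

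\begin{fact}[{\cite[Theorem 1.4]{KLP}}]\label{klp}
Let a connected locally finite graph be quasi-isometrically embedded in $\SO_0(2,k)$. Suppose that $\mu_2(\lambda^{-1}\lambda')\ge c^{-1}d(\lambda,\lambda')-c$ for all vertices $\lambda,\lambda'$. Then the graph is Gromov hyperbolic, and $\Pi$ extends continuously to its boundary. Distinct boundary points give planes with $\Pi\oplus\Pi'^\perp=\R^{2,k}$.
\end{fact}

\begin{lemma}\label{partition}
If $\Lambda$ is proper and cocompact, every null line lies in exactly one plane of $\LL(\Lambda)$. Moreover $\LL(\Lambda)$ is homeomorphic to $\mathbb S^{k-1}$, and $k$ is even.
\end{lemma}

\begin{proof}
By Fact \ref{klp}, $\LL(\Lambda)$ is compact and its planes meet pairwise trivially. Given a null line, take $x_n\in\AdS_{k+1}$ converging projectively to it, and take $\lambda_n$ near $x_n$. Then $\lambda_n\to\infty$, and $x_n$ stays at bounded Euclidean distance from $\Pi(\lambda_n)$. So the line lies in a limit plane.

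Each isotropic plane is spanned by $\epsilon_1+v$ and $\epsilon_2+v'$, for a unique orthonormal pair $v,v'\in\R^k$. The map $\Pi\mapsto v$ is a continuous bijection from $\LL(\Lambda)$ to $\mathbb S^{k-1}$, hence a homeomorphism. Then $v\mapsto v'$ is a unit vector field on $\mathbb S^{k-1}$, so $k$ is even.
\end{proof}

It follows that nested proper cocompact subsets have the same limit set. In particular, all large sets $\Lambda(B,r)$ have the same limit set $\LL$. Since $\mu_2\to\infty$ on $\Lambda$, we also have $\LL(g\Lambda)=g\LL(\Lambda)$, and right multiplication by a compact set does not change the limit set.

\subsection{The case $k\ge3$}
Here $G=S\times C$. Let $T$ be the stabilizer of $\LL$ in $\SO_0(2,k)$, and $\widetilde T$ its preimage in $S$. For $\gamma=(\gamma_1,\gamma_2)\in\Gamma$ and $s\in S$, we have $\gamma_1s=\gamma s\gamma_2^{-1}$. So $\gamma_1\Lambda(B,r)\subset\Lambda(B',r')$ for suitable $B'$ and $r'$. Therefore
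$$\Gamma\subset\widetilde T\times C.$$

\begin{lemma}
The group $T$ acts properly on $\AdS_{k+1}$.
\end{lemma}

\begin{proof}
Otherwise, the Cartan decomposition of $J$ gives elements $g_n=\kappa_na(t_n,0)\kappa_n'$ of $T$ with $t_n\to\infty$, $\kappa_n\to\kappa$ and $\kappa'_n\to\kappa'$ in $\operatorname O(2,k)$. Put $v_\pm=\epsilon_1\pm\phi_1$, and let $w$ be a null vector of $\langle v_+,v_-\rangle^\perp=\R^{1,k-1}$. Let $\Pi_n\in\LL$ contain $\kappa_n'^{-1}w$. These planes converge to the plane $\Pi\in\LL$ containing $\kappa'^{-1}w$.

If $\kappa'\Pi\perp v_-$, then $\kappa'\Pi=\langle v_-,w\rangle$, because isotropic subspaces have dimension at most two. By Lemma \ref{partition}, this happens for at most one line $\R w$.

For every other $w$, the plane $g_n\Pi_n\in\LL$ contains $\kappa_nw$ and a line converging to $\R\kappa v_+$. So $\kappa\langle v_+,w\rangle\in\LL$. As $k\ge3$, there are infinitely many such lines $\R w$. This gives several planes of $\LL$ through $\kappa v_+$, a contradiction.
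\end{proof}

So $\widetilde T\times C$ acts properly on $X$, and $\Gamma$ is a uniform lattice in it. In particular $T$ is unimodular, proper and cocompact. Its limit set is $\LL$, since $\Lambda(B,r)$ lies within bounded distance of $T$. By Lemma \ref{sharp} and Fact \ref{klp}, $T$ is a hyperbolic locally compact group with boundary $\mathbb S^{k-1}$.

By \cite[Proposition 5.10 and Theorem 7.3]{CCMT}, a unimodular non-elementary hyperbolic locally compact group is, modulo a compact normal subgroup, either a virtually connected simple Lie group of rank one or totally disconnected.

\subsubsection{$T^0$ is not compact}
In view of the boundary, the simple factor is $\fso(1,k)$, $\mathfrak{su}(1,k/2)$, $\mathfrak{sp}(1,k/4)$, or $\mathfrak f_{4(-20)}$ with $k=16$. Here $k\ge4$ is even. The only non-trivial irreducible real representations of dimension at most $k+2$ are the standard ones of $\fso(1,k)$ and $\mathfrak{su}(1,k/2)$. The first has $\mu_2=0$, which Lemma \ref{sharp} excludes.

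So $T$ contains a conjugate of $\operatorname{SU}(1,k/2)$ and is transitive. The group $\widetilde T\times C$ is then transitive on $X$ with compact isotropy, and has finitely many components. Case (1) holds with $G'=\widetilde T^0\times C$ and $R=1$.

\subsubsection{$T^0$ is compact}
A compact normal subgroup moves the points of $T$ a bounded distance, so it preserves each plane of $\LL$. Suppose that $0\ne y\in\operatorname{Lie}(T)$. By Lemma \ref{partition}, $y$ preserves the null cone, so $q\circ y$ is proportional to $q$. As $y$ is skew and elliptic, it is a multiple of a complex structure. Then $\LL$ is the set of null complex lines, and $T$ contains $\operatorname U(1,k/2)$. This is a contradiction.

So $T$ is discrete. It is finitely generated and linear, hence virtually torsion-free. This gives case (3).

\subsection{The case $k=2$}\label{sl2}
Write $\R^{2,2}=\R^2\otimes\R^2$ and $g=g_1\otimes g_2$. Let $t_i(g)$ be the displacement of a base point of $\HH^2$ under $g_i$. Then $2\mu_1=t_1+t_2$ and $2\mu_2=|t_1-t_2|$.

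The isotropic planes form two families, $\eta\otimes\R^2$ and $\R^2\otimes\eta$, and $\Pi(g)$ is in the first exactly when $t_1>t_2$. Planes from different families intersect. By Lemma \ref{partition}, $\LL$ is one whole family. Number the factors so that it is the first.

\begin{lemma}\label{first}
For large $B$ and $r$, the first projection $\Lambda(B,r)\to\PSL(2,\R)$ is coarsely onto, and preimages of bounded sets are bounded.
\end{lemma}

\begin{proof}
We have $t_1>t_2$ outside a bounded subset of $\Lambda(B,r)$. This gives the second assertion.

For $\eta\in\R P^1$, take a geodesic ray $(\lambda_i)$ in the graph, from a fixed vertex to $\eta\otimes\R^2$. Put $\varphi(i,j)=(t_1-t_2)(\lambda_i^{-1}\lambda_j)$ for $i\le j$. Its absolute value grows linearly with $j-i$, and it changes by a bounded amount when $i$ or $j$ changes by one. So it has constant sign when $j-i$ exceeds a uniform constant. This sign is positive, as one sees for $i=0$.

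Hence the first projections of the $\lambda_i$ form a uniform quasigeodesic ray of $\HH^2$ ending at $\eta$. By the Morse lemma, these rays coarsely cover $\HH^2$.
\end{proof}

In type (T), the projection coming from $Z$ is not coarsely onto. So in both types the first factor corresponds to a normal subgroup $\tSL$ of $G$. It acts simply transitively on the fibres of $X\to Y=S\backslash X$, and $G/S$ acts properly on $Y$.

Let $\pi:G\to\Isom(\HH^2\times Y)$ be the resulting homomorphism. Its image $G_1$ is closed and transitive. The group $\Gamma$ is cocompact on $Y$. The elements of $\Gamma$ with bounded displacement on $Y$ and bounded $\ell$ agree, up to bounded right factors, with the lifts of the sets $\Lambda(B,r)$. So Lemma \ref{first} shows that $E=\overline{\pi(\Gamma)}$ is cocompact in $G_1$, and that
\begin{equation}\label{finite}
\text{a subset of $\Gamma$ on which $\pi$ and $\ell$ are bounded is finite.}
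\end{equation}

A quasimorphism is bounded on commutators. Fix $\gamma\in\Gamma$. By \eqref{finite}, there are only finitely many commutators $[\gamma,\sigma]$ with $\sigma\in\Gamma$ and $\pi(\sigma)$ in a given compact neighbourhood of $1$. By continuity, $x\mapsto[\pi(\gamma),x]$ is trivial near $1$ in $E$. Hence $E^0$ is central in $E$.

By \eqref{finite} again, $\Gamma\cap\ker\pi$ has $O(r)$ elements with $|\ell|\le r$. Its finitely generated subgroups therefore have at most linear growth. By (F3) it is finitely generated, so it is virtually cyclic. This gives case (2), and the trichotomy is proved. \qed

\section{Fundamental groups, proof of Theorem \ref{pi1}.}\label{s8}

In case (3), the first projection of $X$ induces the fibration in (b). Its fibres are compact quotients of $Y$.

\subsection{Case (2)}
We keep the notation of \ref{sl2}. Since $E^0$ is central, $E$ is unimodular. By (F4) it has finite covolume in $G_1$. By Lemma \ref{lattice}, the image of $E$ in $Q(G_1)$ is a uniform lattice. It equals the image of $\Gamma$, which is dense in it.

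The kernel of $E\to Q(G_1)$ is an amenable Lie group with abelian identity component, so it is amenable as an abstract group. Hence the kernel of $\Gamma\to Q(G_1)$ is amenable, and (F3) applies.

\subsection{Case (1)}
If $G'$ has compact isotropy, we use Corollary \ref{riem} with $Q=Q(G')$. Otherwise, take $G',S',L,R$ from Sect.~\ref{s5} and put $Q=Q(G'/S')$.

The group $L/R$ acts properly and cocompactly on $Y$. So the image $E$ of $L$ in $G'/S'$ is closed and cocompact, $E^0$ is solvable, and $(L\cap S')/R$ is compact. The kernel of $L\to Q$ is therefore amenable, and its intersection $\Theta$ with $\Gamma$ is virtually polycyclic.

Let $\Delta$ be the closure of the image of $\Gamma$ in $Q$. It contains the image of $L$, because $L\subset\overline{\Gamma S'}$ by construction. By Lemma \ref{lattice}, it remains to show that $\Delta$ has finite covolume.

\subsubsection{Types (B) and (M)}
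Put $S=JN$. The group $G'$ maps onto $G/S$, and $(G'\cap S)/S'$ is amenable. So $Q=Q(G/S)$. The centralizer $C$ of $J$ in $G$ maps onto $Q$.

The compact manifold $\Gamma\backslash G/J$ carries a volume coming from a $G$-invariant volume on $G/J$. The right action of $C$ multiplies this finite volume by constants, so it preserves it. Its image under the $C$-equivariant map $\Gamma\backslash G/J\to\Delta\backslash Q$ is a finite $Q$-invariant measure.

\subsubsection{Type (U)}
Here $H=\overline{\Gamma N}$ is cocompact in $G$. Filter $\fg$ by $\fg$ itself, followed by the lower central series of $\operatorname{Lie}(N)$. The group $N$ acts trivially on the graded pieces $\operatorname{gr}_i\fg$. Choose a generator $w_i$ of the top exterior power of $\operatorname{gr}_i\fl$, and put
$$w=\bigotimes_iw_i\in\bigotimes_i\Lambda(\operatorname{gr}_i\fg).$$

The group $\Gamma$ normalizes a lattice of $L^0$, so it acts on $\fl$ with determinant $\pm1$. Hence $H$ preserves $\{\pm w\}$, and the orbit $Gw$ is compact. So $G$ acts on the span of this orbit through a bounded group, and every non-compact simple factor of a Levi subgroup fixes $w$. Since $L^0N=H^0$, these factors normalize $H^0$.

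The normalizer $G_2$ of $H^0$ therefore maps onto $Q$. The group $H/H^0$ is discrete and cocompact in $G_2/H^0$, so $H\backslash G_2$ has a finite invariant measure. Its image on $\Delta\backslash Q$ is the required measure.

\subsubsection{The fibration}
By Selberg's lemma, we may assume that the lattice $\Delta$ is torsion-free. The isotropy of $G'$ maps into a maximal compact subgroup $K_Q$ of $Q$. This gives an equivariant submersion $X\to Q/K_Q$, which descends to $M\to\Delta\backslash Q/K_Q$. Since $M$ is compact, this map is a fibre bundle. Theorems \ref{pi1} and \ref{main} are proved. \qed

\end{document}
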